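\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\loc}{\textup{loc}}
\newcommand{\dl}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\dt}{\partial_t}
\newcommand{\nb}{\nabla}
\newcommand{\jb}{\langle\nabla\rangle}
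\newcommand{\wto}{\rightharpoonup}

\numberwithin{equation}{section}

\begin{document}
\title[Scattering outside the sound cone]{Large data scattering outside the sound cone for the Gross--Pitaevskii equation on $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy-critical Gross--Pitaevskii equation with non-vanishing boundary conditions, with no smallness, symmetry, or decay assumption. We prove that every finite-energy solution converges in the energy norm to a linear wave outside every cone that expands faster than sound. Inside the sound cone, along subsequences of times, it resolves in $L^4$ into finitely many non-radiative solutions. We also identify the scattering threshold as the least energy of a non-zero non-radiative solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of large solutions to the Gross--Pitaevskii equation
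\begin{equation}\label{GP}
i\dt u+\Delta u=(|u|^2-1)u,\qquad (t,x)\in\R\times\R^4,
\end{equation}
with $|u|\to1$ at spatial infinity. The equation describes excitations of a superfluid or a Bose--Einstein condensate at rest. It conserves the energy
\[
E=\frac12\int|\nb u|^2\,dx+\frac14\int q^2\,dx,\qquad q:=|u|^2-1 .
\]
Up to a constant phase, the functions of finite energy are $u=1+v$ with $v=a+ib$ in $\E:=H^1_{\rm real}+i\dot H^1_{\rm real}$; see \cite{Gerard, KOPV}. For $\Omega\subset\R^4$, we write
\[
\|v\|_{\E(\Omega)}^2:=\int_\Omega 2a^2+|\nb v|^2\,dx .
\]

G\'erard \cite{Gerard} constructed global finite-energy solutions in dimensions two and three. In dimension four the cubic term is energy-critical, and his result required small energy. Killip, Oh, Pocovnicu, and Vi\c{s}an \cite{KOPV} removed this restriction with the help of \cite{RV}: all data in $\E$ lead to a unique solution $v\in C(\R;\E)$. These are the \emph{solutions} of this paper. The bounds in \cite{KOPV} are local in time, and the behavior as $t\to\infty$ was left open there.

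We recall what is known about this question. The linearization of \eqref{GP} is $i\dt v+\Delta v=2\Re v$. We call its solutions in $C(\R;\E)$ \emph{free waves}. They conserve the $\E$-norm and obey Bogoliubov's dispersion relation
\[
H(\xi)=|\xi|\sqrt{2+|\xi|^2}.
\]
All group velocities $\nb H(\xi)$ exceed the speed of sound $\sqrt2$ in modulus. Gustafson, Nakanishi, and Tsai \cite{GNT1} proved that small solutions \emph{scatter}, that is, approach a free wave in $\E$. For small data in three dimensions, see \cite{GNT3, GHN, KMV}. Large solutions need not scatter: Mari\c{s} \cite{Maris} found travelling waves of every speed in $(0,\sqrt2)$. There are none of speed greater than $\sqrt2$; see \cite{Gravejat, Maris2}. One expects a general solution to split into travelling waves and a free wave. In particular, it was conjectured in three dimensions that scattering holds below the least energy of a travelling wave \cite{BS, GNT3}.

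Our main result shows that the free wave exists for all data in the energy space. It also shows that the rest of the solution cannot outrun sound.

\begin{theorem}\label{THM:1}
Let $v$ be a solution. There is a unique free wave $v_+$ such that
\begin{equation}\label{main}
\lim_{t\to\infty}\|v(t)-v_+(t)\|_{\E(\{|x|\geq\sigma t\})}=0\qquad\text{for every }\sigma>\sqrt2 .
\end{equation}
More precisely, let $\V$ be the set of limits of $x_n/t_n$ along sequences for which $t_n\to\infty$ and $v(t_n,x_n+\cdot)$ does not converge weakly to zero. Then $\V$ is a compact subset of $\{|y|\leq\sqrt2\}$, and
\begin{equation}\label{main2}
\lim_{t\to\infty}\|v(t)-v_+(t)\|_{\E(t\Gamma)}=0
\end{equation}
for every closed set $\Gamma\subset\R^4$ disjoint from the convex hull of $\V$.
\end{theorem}

\begin{remark}
The waves of \cite{Maris} show that $\sqrt2$ cannot be lowered in \eqref{main}. Moreover, as $\sigma\downarrow\sqrt2$, the regions in \eqref{main} capture all of the energy of $v_+$; see \eqref{all}.
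\end{remark}

The closest earlier results concern other equations. Duyckaerts, Kenig, and Merle \cite{DKM} proved the analogue of \eqref{main} for bounded global solutions of the energy-critical wave equation, where the speed of propagation is finite. Tao \cite{Tao07} separated radiation from bound states for NLS with vanishing boundary conditions in dimensions five and higher. Liu and Soffer \cite{LS} did so for radial solutions with localized interactions.

Two difficulties are particular to \eqref{GP}. First, the speed of propagation is infinite, so the cone in \eqref{main} has to come from the nonlinear structure. Second, the background creates quadratic terms. These are mass-critical on $\R^4$, so Strichartz estimates alone cannot show that they are negligible for a wave of small amplitude and large energy.

In Section~\ref{SEC:half}, we prove that a solution scatters in any moving half-space in which its amplitude tends to zero. The proof combines the bilinear restriction theorem \cite{Tao03, CH} with a splitting into incoming and outgoing waves, in the spirit of Enss \cite{Enss}. In Section~\ref{SEC:sound}, we show that the amplitude does tend to zero outside the sound cone. The density solves a wave equation whose source is a non-negative stress tensor. Hence a supersonic concentration would emit sound at a positive rate, which finite energy forbids. This is a dynamical version of the argument for travelling waves in \cite{Gravejat, Maris2}.

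\medskip

Our second result concerns the interior of the cone. Reversing time gives a free wave $v_-$. We call a solution \emph{non-radiative} if $v_+=v_-=0$; travelling waves are examples. Let $E_*$ be the infimum of the energies of non-zero non-radiative solutions.

\begin{theorem}\label{THM:2}
\textup{(i)} We have $E_*>0$. The infimum is attained by a solution whose orbit is precompact in $\E$ modulo translations.

\textup{(ii)} Let $v$ be a solution and $t_n\to\infty$. Along a subsequence, there are $J\geq0$ non-zero non-radiative solutions $w^j$, and points $x_n^j$ with $x_n^j/t_n\to y^j\in\V$ and $|x_n^j-x_n^k|\to\infty$ for $j\neq k$, such that
\[
\Big\|v(t_n)-\sum_{j=1}^Jw^j(0,\cdot-x_n^j)\Big\|_{L^4}\to0
\quad\text{and}\quad
\tfrac12\|v_+\|_\E^2+\sum_{j=1}^JE(w^j)\leq E(v).
\]

\textup{(iii)} A solution scatters as $t\to\infty$ if and only if $\liminf_{t\to\infty}\|v(t)\|_{L^4}=0$. All solutions with $E<E_*$ scatter, and the solution in \textup{(i)} does not.
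\end{theorem}

Part (i) is in the spirit of Kenig and Merle \cite{KM}. By (iii), the four-dimensional form of the conjecture above is equivalent to the assertion that $E_*$ is the least energy of a travelling wave. We do not prove that assertion. Nor do we prove the full soliton resolution: we do not show that the $w^j$ are travelling waves, and the convergence in (ii) is in $L^4$ only.

\section{Notations and Preliminary Lemmas}

\subsection{Notations}
We fix $E_0>0$ and consider only solutions with $E\leq E_0$. Implicit constants may depend on $E_0$. We set $\jb=\sqrt{2-\Delta}$ and $H=|\nb|\jb$.

For dyadic $N$, the Littlewood--Paley operator $P_{\leq N}$ has a symbol equal to $1$ for $|\xi|\leq N$ and to $0$ for $|\xi|\geq2N$. We define $P_N$ and $P_{>N}$ as usual, and put
\[
\Pi_M=P_{\leq M}-P_{\leq 1/M},\qquad \|g\|_B=\sup_NN^{-2}\|P_Ng\|_{L^\infty}\lesssim\|g\|_{L^2}.
\]
A symbol is \emph{Mikhlin} if $|\partial^\alpha m(\xi)|\lesssim_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$. A pair $(p,r)$ is \emph{admissible} if $p\geq2$ and $\frac1p+\frac2r=1$.

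To a solution $v=a+ib$ we attach the vector $f=(a,\nb a,\nb b)$. Conservation of energy and the bound proved in \cite[Section 3]{KOPV} give
\begin{equation}\label{unit}
\|v\|_{L^\infty_t\E}+\|\nb v\|_{L^p_tL^r_x(I\times\R^4)}\lesssim1
\end{equation}
for $|I|\leq1$ and $(p,r)$ admissible. In particular, on such intervals $f$ is bounded in $L^3_{t,x}\cap L^2_tL^4_x$, and $v$ is bounded in $L^6_{t,x}\cap L^4_tL^8_x$.

We write $v_n\to w$ for convergence in $L^3_{\loc}(\R^4)$, locally uniformly in time. This implies that $v_n(t)\wto w(t)$ in $\E$, and that $\Pi_Mv_n\to\Pi_Mw$ locally uniformly in spacetime.

\begin{lemma}\label{LEM:cpt}
Every sequence of solutions has a subsequence converging to a solution $w$, and $E(w)\leq\liminf E(v_n)$ along it.
\end{lemma}

\begin{proof}
The derivatives $\dt v_n$ are bounded in $L^\infty_tH^{-1}_{\loc}$. The theorems of Rellich and Arzel\`a--Ascoli yield a limit, which solves the equation and obeys \eqref{unit}. For this limit, $\nb(qu)\in L^1_{t,\loc}L^2_x$, so $\nb w\in C_tL^2_x$ by Duhamel's formula. Also $\Re w\in L^\infty_tH^1_x$ has its time derivative in $L^\infty_tH^{-1}_x$, so $\Re w\in C_tL^2_x$. The energy is weakly lower semicontinuous.
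\end{proof}

\subsection{The normal form and the radiation}
We use the normal form of Gustafson, Nakanishi, and Tsai \cite{GNT2, GNT3}:
\[
A=a+\jb^{-2}|v|^2,\qquad Z=\jb A+i|\nb|b,\qquad W(t)=e^{itH}Z(t).
\]
Then $Z$ is bounded and continuous in $L^2$, and $v_n\to w$ implies weak convergence of the corresponding $Z_n(t)$.

From $\dt a=-\Delta b+qb$ and $\dt b=\Delta a-q-qa$, we get $\dt|v|^2=2\dv(b\nb a-a\nb b)-2qb$. Hence
\[
\dt A=-\Delta b-\jb^{-2}\dv G,\qquad \dt b=-\jb^2A-qa,
\]
where $G=4a\nb b+\nb(|v|^2b)$. Therefore
\begin{equation}\label{Zeq}
\dt Z+iHZ=\M\N,\qquad \N=(qa,\nb(qa),G),
\end{equation}
where
\[
\M(n_1,n_2,n_3)=-i|\nb|\jb^{-2}(2n_1-\dv n_2)-\jb^{-1}\dv n_3 .
\]
The symbols of $\M$ satisfy $|\partial^\alpha m|\lesssim\min(|\xi|,1)|\xi|^{-|\alpha|}$. Moreover,
\begin{equation}\label{N}
\N=\Q(f)+O(|v|^2|f|),\qquad \Q(f):=(2a^2,4a\nb a,4a\nb b).
\end{equation}
By \eqref{unit},
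\begin{equation}\label{Nbd}
\|\N\|_{L^\infty_tL^1_x}+\|\N\|_{L^1_tL^2_x(I\times\R^4)}\lesssim1\qquad\text{for }|I|\leq1 .
\end{equation}
We recover $f$ from $Z$ through
\begin{equation}\label{fZ}
f=\Re(\RR Z)+\G*|v|^2,\qquad \RR=\big(\jb^{-1},\nb\jb^{-1},-i\nb|\nb|^{-1}\big).
\end{equation}
Here $\G$ is the kernel of $-(\jb^{-2},\nb\jb^{-2},0)$. It satisfies $\int_{|x|\geq d}|\G|\lesssim e^{-d}$ for $d\geq0$.

By \cite[Theorem 2.1]{GNT1}, for admissible $(p,r)$,
\begin{equation}\label{disp}
\begin{aligned}
\|P_Ne^{-itH}g\|_{L^\infty}&\lesssim|t|^{-2}\|g\|_{L^1},\\
\|P_Ne^{-itH}g\|_{L^p_tL^r_x}&\lesssim\min(N,1)^{\frac12-\frac1r}\|P_Ng\|_{L^2}.
\end{aligned}
\end{equation}
With \eqref{Zeq}, \eqref{Nbd}, and Bernstein's inequality, this gives
\begin{equation}\label{far}
\|P_N(W(t_2)-W(t_1))\|_{L^\infty}\lesssim\int_{t_1}^{t_2}\min(N^5,t^{-2})\,dt .
\end{equation}
Thus $W(t)$ has weak limits $W_\pm\in L^2$ as $t\to\pm\infty$; compare \cite{Tao07}. We \emph{define} the free waves $v_\pm$ by
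\[
\jb\Re v_\pm+i|\nb|\Im v_\pm=e^{-itH}W_\pm .
\]
Then $(\Re v_\pm,\nb\Re v_\pm,\nb\Im v_\pm)=\Re(\RR e^{-itH}W_\pm)$, and non-radiative means $W_\pm=0$.

For $g\in L^2$ and closed $\Gamma\subset\R^4$, density, \eqref{disp}, and non-stationary phase give
\begin{equation}\label{free}
\lim_{t\to\infty}\|e^{-itH}g\|_B=0,\qquad
\limsup_{t\to\infty}\|e^{-itH}g\|_{L^2(t\Gamma)}\lesssim\|\hat g\|_{L^2(\{\nb H\in\Gamma\})}.
\end{equation}
Likewise, free waves tend to zero in $L^4$. Since $|\nb H|>\sqrt2$, every free wave $v_L$ satisfies
\begin{equation}\label{all}
\lim_{\sigma\downarrow\sqrt2}\ \liminf_{t\to\infty}\|v_L(t)\|_{\E(\{|x|\geq\sigma t\})}=\|v_L\|_\E .
\end{equation}

\subsection{The quadratic terms}
For a continuous $g:I\to L^2$, let
\[
\|g\|_{V^p}=\sup_t\|g(t)\|_{L^2}+\sup_{t_0<t_1<\cdots}\Big(\sum_j\|g(t_{j+1})-g(t_j)\|_{L^2}^p\Big)^{1/p}.
\]
We set $\|Y\|_X=\|e^{itH}Y\|_{V^{7/4}}$.

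We use the embedding $V^{7/4}\subset U^2$ of \cite{KochTataru, HHK}. It says that $Y$ is a sum of functions $\sum_j1_{I_j}(t)e^{-itH}g_j$, with disjoint intervals $I_j$ and $\sum_j\|g_j\|_{L^2}^2\leq1$, and with coefficients of $\ell^1$-norm $O(\|Y\|_X)$. Consequently, an estimate for $e^{-itH}$ in a mixed Lebesgue norm with all exponents at least $2$ extends to $X$. In particular,
\begin{equation}\label{Str}
\|Y\|_{L^3_{t,x}\cap L^2_tL^4_x}\lesssim\|Y\|_X,\qquad\|P_{\leq N}Y\|_{L^3_{t,x}}\lesssim N^{\frac16}\|Y\|_X .
\end{equation}
If $\D(t)=\int_{t_0}^te^{it'H}F\,dt'$, the dual Strichartz estimate on each subinterval gives $\|\D\|_{V^{3/2}}\lesssim\|F\|_{L^{3/2}_{t,x}}$. Hence
\begin{equation}\label{Duh}
\|\D\|_{V^{7/4}}\lesssim\|\D\|_{L^\infty_tL^2_x}^{1/7}\|F\|_{L^{3/2}_{t,x}}^{6/7}\lesssim\|F\|_{L^{3/2}_{t,x}} .
\end{equation}

\begin{lemma}\label{LEM:bil}
Let $\|Y_1\|_X,\|Y_2\|_X\leq1$, and let $Y_1$ have spatial frequencies in a compact set $K_1\not\ni0$.

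\textup{(a)} If $Y_2$ has frequencies in a compact set $K_2\not\ni0$ disjoint from $K_1$, then $\|Y_1Y_2\|_{L^{10/7}_{t,x}}\lesssim_{K_1,K_2}1$.

\textup{(b)} For $N\geq1$, we have $\|Y_1P_{>N}Y_2\|_{L^{3/2}_{t,x}}\lesssim_{K_1}N^{-1/8}$.
\end{lemma}

\begin{proof}
(a) We use the bilinear restriction theorem of Tao \cite{Tao03}, in the form given by Candy and Herr \cite[Theorem 1.1 and Lemma 2.1]{CH}. In four space dimensions, it bounds $\|Y_1Y_2\|_{L^p_{t,x}}$ by the $V^2$ norms of the profiles for every $p>\frac75$. The hypotheses are that the frequencies lie in two sufficiently small balls, on which the phase is smooth with definite Hessian and has separated gradients. On $\R^4\setminus\{0\}$, the Hessian of $H$ is positive definite and $\nb H$ is injective. So a finite partition of $K_1$ and $K_2$ proves (a).

(b) We use a spatial coordinate as the evolution variable, as in \cite{IK}. It suffices to treat $P_NY_2$ and to localize both factors to narrow sectors. After a rotation, $\xi_1$ has a fixed sign on each sector and $|\xi_1|\gtrsim|\xi|$ there.

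For $N\geq1$, the phases $N^{-2}H(N\xi)$ are uniformly smooth and uniformly convex on $|\xi|\sim1$. Their $\xi_1$-derivatives are bounded away from zero on the sector. Plancherel's theorem gives an $L^\infty_{x_1}L^2_{t,x'}$ bound for the evolution, and its kernel is $O(|(t,x)|^{-2})$. By \cite{KeelTao} and rescaling,
\[
\|e^{-itH}P_Ng\|_{L^p_{x_1}L^r_{t,x'}}\lesssim N^{2-\frac1p-\frac5r}\|g\|_{L^2}
\]
for admissible $(p,r)$ and $\hat g$ supported in the sector. The same argument applies on $K_1$, with a constant depending on $K_1$. Now use $(\frac{12}5,\frac{24}7)$ for $Y_1$, use $(4,\frac83)$ for $P_NY_2$, and apply H\"older's inequality.
\end{proof}

The next lemma says that waves of small amplitude interact weakly, whatever their energy.

\begin{lemma}\label{LEM:tri}
Let $Y_1^n,Y_2^n,Y_3^n$ be bounded in $X$ on intervals $I_n$. Let $0\leq\chi_n(t,x)\leq1$ with $\|\nb_x\chi_n\|_{L^\infty}\to0$. Suppose that
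\begin{equation}\label{amp}
\sup_{\{\chi_n\neq0\}}|\psi*Y_j^n|\to0\qquad\text{for $j=1,2$ and all }\hat\psi\in C_c^\infty(\R^4\setminus\{0\}).
\end{equation}
Then
\[
\int_{I_n}\!\int\chi_n\,(\jb^{-1}Y_1^n)\,Y_2^n\,Y_3^n\,dx\,dt\to0,
\]
and the same holds if any of the factors are conjugated.
\end{lemma}

\begin{proof}
We drop the index $n$ and fix $1\leq M\leq M'$. By \eqref{Str}, replacing $Y_1$ by $\Pi_MY_1$ costs $O(M^{-1/6})$. By \eqref{Str} and Lemma~\ref{LEM:bil}(b), applying $P_{\leq M'}-P_{\leq1/M}$ to $Y_2$ and $Y_3$ costs a further $O(M^{-1/6})+O_M(M'^{-1/8})$. So it suffices to treat fixed $M$ and $M'$. By a finite smooth partition of unity, we may assume that $Y_j$ has frequencies in a compact set $K_j\subset\{|\xi|\geq1/M\}$ of diameter at most $1/(10M)$. We absorb $\jb^{-1}$ into $Y_1$.

Suppose that $K_j\cap K_k=\emptyset$ for some pair. We may take $j\in\{1,2\}$. Then $\chi Y_jY_k$ is bounded in $L^{10/7}_{t,x}$ by Lemma~\ref{LEM:bil}(a). It tends to zero in $L^3_{t,x}$ by \eqref{amp} and \eqref{Str}. Hence it tends to zero in $L^{3/2}_{t,x}$, while the third factor is bounded in $L^3_{t,x}$.

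Otherwise the three sets meet pairwise. Then $|\pm\xi_1\pm\xi_2\pm\xi_3|\geq3/(5M)$ for $\xi_j\in K_j$. So the product $\mathcal P$ of the three factors equals $\dv(k*\mathcal P)$ for a fixed Schwartz function $k$. The integral is therefore $O(\|\nb\chi\|_{L^\infty}\|\mathcal P\|_{L^1_{t,x}})$, which tends to zero.
\end{proof}

\section{Scattering in Moving Half-Spaces}\label{SEC:half}

The goal of this section is the following proposition.

\begin{proposition}\label{PROP:half}
Let $-\frac52\leq s<\sigma\leq\frac52$. If $\|v(t)\|_{L^4(\{x_1\geq st\})}\to0$ as $t\to\infty$, then $\|v(t)-v_+(t)\|_{\E(\{x_1\geq\sigma t\})}\to0$.
\end{proposition}

When a time interval $I$ is understood, we write $\Omega_s=\{(t,x):t\in I,\ x_1\geq st\}$. On any half-space, Sobolev's inequality (by reflection) and H\"older's inequality give
\begin{equation}\label{L6}
\|v\|_{L^6}^6\leq\|v\|_{L^4}^2\|v\|_{L^8}^4\lesssim\|v\|_{L^4}^2\|\nb v\|_{L^{8/3}}^4\lesssim\|v\|_{L^4}^2\|f\|_{L^3}^3 .
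\end{equation}
With \eqref{N}, this yields
\begin{equation}\label{N32}
\|\N\|_{L^{3/2}(\Omega_s)}\lesssim\|f\|_{L^3(\Omega_s)}^2 .
\end{equation}

\subsection{Incoming and outgoing waves}
Fix a smooth non-decreasing function $\theta$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. For $|s|\leq3$ and $0<\dl\leq1$, let $P^+$ be the multiplier with symbol $\theta((\partial_1H(\xi)-s)/\dl)$, and let $P^-=1-P^+$.

Waves in the range of $P^+$ stay in the half-space forward in time. Waves in the range of $P^-$ stay near it backward in time. Hence the sources outside the half-space can be discarded.

\begin{lemma}\label{LEM:rep}
Let $I=[t_0,t_1]$ with $t_0\geq\dl^{-20}$. Let $0\leq\chi\leq1$ with $\chi=1$ on $\Omega_s$. Define
\begin{align*}
\D(t)&=\int_{t_0}^te^{it'H}\M(\chi\N)\,dt',\\
\tilde Z(t)&=e^{-itH}\big[W(t_0)+\D(t)+P^+\big(W(t_1)-W(t_0)-\D(t_1)\big)\big].
\end{align*}
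Then $\|\tilde Z\|_X\lesssim1+\|\D\|_{V^{7/4}}$. Moreover, for every Mikhlin multiplier $\mathcal T$ and $t\in I$,
\begin{align}
\|\mathcal T(Z-\tilde Z)(t)\|_{L^2(\{x_1\geq(s+3\dl)t\})}&\lesssim t^{-3/2},\label{rep2}\\
\|\mathcal T(Z-\tilde Z)\|_{L^3(\Omega_{s+3\dl})}^3&\lesssim t_0^{-1/2}\big(1+\|\tilde Z\|_X^2\big).\label{rep3}
\end{align}
The constants do not depend on $s$, $\dl$, $I$, or $\chi$.
\end{lemma}

\begin{proof}
The first bound is immediate. Put $g=(1-\chi)\N$, so that $g(t')$ is supported in $\{y_1\leq st'\}$. By \eqref{Zeq},
\[
(Z-\tilde Z)(t)=\int_{t_0}^tP^-e^{-i(t-t')H}\M g(t')\,dt'-\int_t^{t_1}P^+e^{-i(t-t')H}\M g(t')\,dt' .
\]
Let $t_*=\max(t,t')$. We claim that both integrands satisfy
\begin{equation}\label{prop}
\|\mathcal TP^\pm e^{-i(t-t')H}\M g(t')\|_{L^2(\{x_1\geq(s+3\dl)t\})}\lesssim t_*^{-5/2}\|g(t')\|_{L^1\cap L^2}.
\end{equation}
Given this, \eqref{Nbd} implies \eqref{rep2}. Then \eqref{rep3} follows from $\|h\|_{L^3}^3\leq\|h\|_{L^2}\|h\|_{L^4}^2$, because $Z$ is bounded in $L^2_tL^4_x$ on unit intervals and $\tilde Z$ obeys \eqref{Str}.

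To prove \eqref{prop}, take a dyadic $\mu\sim t_*^{-5/6}$. Since the symbols of $\M$ are $O(|\xi|)$, the part $P_{\leq\mu}$ contributes $O(\mu^3\|g(t')\|_{L^1})$, as required.

For the part $P_{>\mu}$, we take the Fourier transform in $(x_2,x_3,x_4)$. For each fixed $(\xi_2,\xi_3,\xi_4)$, the operator is convolution in $x_1$ with
\[
k(z)=\int e^{i\Phi}m(\xi)\,d\xi_1,\qquad\Phi=z\xi_1-(t-t')H(\xi),
\]
where $m$ is the product of all the symbols. The only relevant values are $z=s(t-t')+3\dl t+\zeta$ with $\zeta\geq0$. By Young's inequality, it suffices to bound $\int_0^\infty|k|\,d\zeta$ uniformly.

Put $\rho=\dl t_*$. The symbol of $P^-$ is supported where $\partial_1H-s\leq2\dl$, and it occurs with $t'\leq t$. The symbol of $P^+$ is supported where $\partial_1H-s\geq\dl$, and it occurs with $t'\geq t$. In both cases,
\[
\partial_1\Phi=\zeta+3\dl t-(t-t')(\partial_1H-s)\geq\zeta+\rho+|t-t'|\dist(\partial_1H-s,[\dl,2\dl]).
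\]
We split $k$ smoothly into the region $|\xi_1|\leq20$ and dyadic regions $|\xi_1|\sim\Lambda$ on which $|\xi_1|\geq10$.

In the first region, $|\partial_1^jm|\lesssim(\dl\mu)^{-j}$. Also $|\partial_1^j\Phi|\lesssim\rho\dl^{-1}\mu^{1-j}$ for $j\geq2$. So each integration by parts gains a factor $(\dl\mu(\zeta+\rho))^{-1}$.

In the other regions, $|\partial_1H|\geq2|\xi_1|$, so the cutoff $\theta$ is locally constant. There $|\partial_1^jm|\lesssim\Lambda^{-j}$ and $\partial_1\Phi\gtrsim\zeta+\rho+|t-t'|\Lambda$. Also $|\partial_1^j\Phi|\lesssim|t-t'|\Lambda^{2-j}$ for $j\geq2$. So each integration by parts gains $(\Lambda(\zeta+\rho))^{-1}$.

Summing, $|k|\lesssim_n(\dl\mu(\zeta+\rho))^{-n}$ for every $n\geq2$. Since $\dl\geq t_*^{-1/20}$, we have $\dl\mu\rho\gtrsim t_*^{1/15}$. Taking $n$ large proves \eqref{prop}.
\end{proof}

\subsection{Spacetime bounds}
The following lemma improves an arbitrary bound $K$ to a fixed bound $C_*$, at the price of a slightly smaller half-space. The length of the time interval plays no role.

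\begin{lemma}\label{LEM:key}
There is $C_*=C_*(E_0)$ such that for every $K$ there exist $\eta,T_*>0$ with the following property. Let $I=[t_0,t_1]$ with $t_0\geq T_*$, let $\dl=t_0^{-1/20}$, and let $|s|\leq\frac52$. If
\[
\|v\|_{L^\infty_tL^4_x(\Omega_s)}\leq\eta\qquad\text{and}\qquad\|f\|_{L^3(\Omega_s)}\leq K,
\]
then $\|f\|_{L^3(\Omega_{s+8\dl})}\leq C_*$.
\end{lemma}

\begin{proof}
Fix $K$. Consider a sequence of solutions, intervals, and slopes satisfying the hypotheses with $\eta\to0$ and $t_0\to\infty$. We suppress the index. It suffices to bound $\limsup\|f\|_{L^3(\Omega_{s+8\dl})}$ in terms of $E_0$ alone.

By \eqref{L6}, $|v|^2\to0$ in $L^3(\Omega_s)$. By \eqref{unit} and the decay of $\G$,
\begin{equation}\label{k1}
\|\G*|v|^2\|_{L^3(\Omega_{s+\dl})}\lesssim\||v|^2\|_{L^3(\Omega_s)}+\dl^{-1/3}e^{-\dl t_0}\to0 .
\end{equation}

First apply Lemma~\ref{LEM:rep} with $\chi=1_{\Omega_s}$. By \eqref{N32} and \eqref{Duh}, the resulting $\tilde Z$ satisfies $\|\tilde Z\|_X\lesssim1+K^2$. Put $\tilde f=\Re(\RR\tilde Z)$. By \eqref{fZ}, \eqref{rep3}, and \eqref{k1}, we have $f-\tilde f\to0$ in $L^3(\Omega_{s+3\dl})$. Hence, by \eqref{N},
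\begin{equation}\label{k2}
\|\N-\Q(\tilde f)\|_{L^{3/2}(\Omega_{s+3\dl})}\to0 .
\end{equation}

Next, let $\hat\psi\in C_c^\infty(\R^4\setminus\{0\})$. We claim that
\begin{equation}\label{k3}
\sup_{\Omega_{s+4\dl}}|\psi*\tilde Z|\to0 .
\end{equation}
Indeed, $\psi*Z$ is a sum of convolutions of $a$, $b$, and $|v|^2$ with fixed Schwartz functions. It tends to zero on $\Omega_{s+4\dl}$ because $\eta\to0$ and $\dl t_0\to\infty$. The same holds for $\psi*(Z-\tilde Z)$, by \eqref{rep2} and the boundedness of $Z-\tilde Z$ in $L^\infty_tL^2_x$.

Now let
\[
\chi'(t,x)=\theta\Big(\frac{x_1-st}{\dl t}-3\Big).
\]
This function vanishes outside $\Omega_{s+4\dl}$, equals $1$ on $\Omega_{s+5\dl}$, and satisfies $\|\nb\chi'\|_{L^\infty}\to0$. Define $\D'$ as in Lemma~\ref{LEM:rep}, with $\chi'$ in place of $\chi$. By \eqref{k2} and \eqref{Str}, uniformly for $t\in I$ and $\|\varphi\|_{L^2}\leq1$,
\[
\langle\D'(t),\varphi\rangle=\int_{t_0}^t\!\int\chi'\Q(\tilde f)\cdot\overline{\M^*e^{-it'H}\varphi}\,dx\,dt'+o(1).
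\]
The integral is a finite sum of expressions of the form in Lemma~\ref{LEM:tri}. Here $Y_1=\tilde Z$, the factor $Y_2$ is a component of $\RR\tilde Z$, and the cutoff is $1_{[t_0,t]}\chi'$. Hypothesis \eqref{amp} is \eqref{k3}. As $t$ and $\varphi$ may vary along the sequence, we obtain $\|\D'\|_{L^\infty_tL^2_x}\to0$. By \eqref{N32} and \eqref{Duh}, it follows that $\|\D'\|_{V^{7/4}}\to0$.

Finally, apply Lemma~\ref{LEM:rep} again, with slope $s+5\dl$ and cutoff $\chi'$. The new function $\tilde Z'$ satisfies $\limsup\|\tilde Z'\|_X\lesssim1$, with a constant independent of $K$. The conclusion follows from \eqref{fZ}, \eqref{Str}, \eqref{rep3}, and \eqref{k1}.
\end{proof}

We enlarge $C_*$ so that it also bounds $\|f\|_{L^3(I\times\R^4)}$ for $|I|\leq1$. From now on, $\eta$ and $T_*$ are the constants given by Lemma~\ref{LEM:key} for $K=2C_*$.

\begin{lemma}\label{LEM:slab}
Let $I$ be a compact interval, $|s|\leq\frac52$, and $\ell\in\R$. Suppose that $\|v(t)\|_{L^4(\{x_1\geq\ell+st\})}\leq\eta$ for all $t\in I$. Then, for some $C_1=C_1(E_0)$,
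\[
\|f\|_{L^3(\{t\in I,\ x_1\geq\ell+st+C_1(1+|I|)^{19/20}\})}\leq C_* .
\]
In particular, if $\|v\|_{L^\infty_tL^4_x(I\times\R^4)}\leq\eta$, then $\|f\|_{L^3(I\times\R^4)}\leq C_*$.
\end{lemma}

\begin{proof}
Let $d_0=0$ and $d_n=d_{n-1}+16\max(2^n,T_*)^{19/20}$. Then $d_n\lesssim2^{19n/20}$. We show by induction that the bound holds on $\{x_1\geq\ell+st+d_n\}$ when $|I|\leq2^n$. The case $n=0$ follows from the choice of $C_*$.

For $n\geq1$, apply the inductive hypothesis to both halves of $I$. This gives the bound $2C_*$ on $\{x_1\geq\ell+st+d_{n-1}\}$. Translate in $t$ and $x_1$ so that this region becomes $\Omega_s$ and $I$ starts at $t_0=\max(2^n,T_*)$. On $I$ we have $8\dl t\leq16t_0^{19/20}$, so Lemma~\ref{LEM:key} closes the induction.

The last assertion follows by letting $\ell\to-\infty$.
\end{proof}

\subsection{Convergence to the radiation}

\begin{proof}[Proof of Proposition~\ref{PROP:half}]
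Fix $s<s'<s''<\sigma$. For all large $k$, Lemma~\ref{LEM:slab} gives
\begin{equation}\label{dyad}
\|f\|_{L^3(\{2^k\leq t\leq2^{k+1},\ x_1\geq s't\})}\leq C_* .
\end{equation}
Let $s_k=s'+8\sum_{j\geq k}2^{-j/20}$. Choose $k_0$ so large that $s_{k_0}\leq s''$ and $2^{k_0}\geq T_*$. We also require that \eqref{dyad} holds for $k\geq k_0$, and that $\|v(t)\|_{L^4(\{x_1\geq st\})}\leq\eta$ for $t\geq2^{k_0}$. We claim that
\[
\|f\|_{L^3(\{2^k\leq t\leq2^n,\ x_1\geq s_kt\})}\leq C_*\qquad\text{for }k_0\leq k\leq n .
\]
We fix $n$ and use downward induction on $k$. The case $k=n$ is trivial. The claim for $k+1$ and \eqref{dyad} give the bound $2C_*$ on $\{2^k\leq t\leq2^n,\ x_1\geq s_{k+1}t\}$. Since $s_k=s_{k+1}+8\cdot2^{-k/20}$, Lemma~\ref{LEM:key} gives the claim for $k$.

Letting $n\to\infty$ and using \eqref{N32}, we conclude that $\N\in L^{3/2}(\{t\geq2^{k_0},\ x_1\geq s''t\})$.

Now fix $0<\dl\leq1$ with $s''+3\dl<\sigma$, and let $t_0=\max(2^{k_0},\dl^{-20})$. Apply Lemma~\ref{LEM:rep} with slope $s''$ and $\chi=1_{\{x_1\geq s''t\}}$. By \eqref{Duh}, $\D(t)$ converges in $L^2$ to some $\D_\infty$.

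Let $t_1\to\infty$ with $t$ fixed. Since $W(t_1)\wto W_+$, weak lower semicontinuity shows that \eqref{rep2} remains true for
\[
e^{itH}\tilde Z(t)=W(t_0)+\D(t)+P^+g,\qquad g:=W_+-W(t_0)-\D_\infty .
\]
As $t\to\infty$, the right-hand side converges in $L^2$ to $W_+-P^-g$. The Fourier support of $P^-g$ lies in $\{\partial_1H\leq s''+2\dl\}$. So \eqref{rep2} and \eqref{free} give
\[
\|\RR(Z(t)-e^{-itH}W_+)\|_{L^2(\{x_1\geq\sigma t\})}\to0 .
\]
By hypothesis and the decay of $\G$, also $\G*|v|^2\to0$ in $L^2(\{x_1\geq\sigma t\})$. The proposition now follows from \eqref{fZ}.
\end{proof}

\section{Non-Radiative Solutions and the Speed of Sound}\label{SEC:sound}

\subsection{Limits of translates}
We call a sequence $(v_n,t_n)$ of solutions and times \emph{settled} if $\|e^{-it_nH}W^n_\pm\|_B\to0$ for both signs. There are two cases of interest:
\begin{itemize}
\item $v_n=v$ is fixed and $t_n\to\infty$ (see \eqref{free});
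\item the $v_n$ are non-radiative and the $t_n$ are arbitrary.
\end{itemize}

\begin{lemma}\label{LEM:lim}
Let $(v_n,t_n)$ be settled.

\textup{(a)} For any points $x_n$, every limit of $v_n(t_n+\cdot,x_n+\cdot)$ is non-radiative.

\textup{(b)} If $M_n\to\infty$, then $\|(1-\Pi_{M_n})v_n(t_n)\|_{L^4}\to0$.
\end{lemma}

\begin{proof}
After translating, we may assume that $t_n=0$ and $x_n=0$. By \eqref{far}, there are $\varepsilon_n\to0$ such that, for all $N$ and $\tau$,
\begin{equation}\label{nw}
\|P_NW_n(\tau)\|_{L^\infty}\lesssim\int_{|\tau|}^\infty\min(N^5,t^{-2})\,dt+N^2\varepsilon_n .
\end{equation}
Any limit therefore obeys $\|P_NW(\tau)\|_{L^\infty}\lesssim|\tau|^{-1}$. This proves (a).

For (b), we use the refined Sobolev inequality \cite{GMO}
\[
\|g\|_{L^4}^2\lesssim\|\nb g\|_{L^2}\sup_NN^{-1}\|P_Ng\|_{L^\infty}.
\]
By the definition of $Z$ and Bernstein's inequality,
\[
N^{-1}\|P_Nv\|_{L^\infty}\lesssim N^{-2}\|P_NZ\|_{L^\infty}+N(1+N)^{-2}.
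\]
So it suffices to show that $N_n^{-2}\|P_{N_n}Z_n(0)\|_{L^\infty}\to0$ whenever $N_n\to0$ or $N_n\to\infty$. In the first case, \eqref{nw} gives the bound $O(N_n^{1/2}+\varepsilon_n)$.

In the second case, suppose the contrary. After translating in space and passing to a subsequence, $N_n^{-2}|P_{N_n}Z_n(0,0)|\geq c>0$. Put
\[
U_n(t,x)=N_n^{-1}v_n(t/N_n^2,x/N_n).
\]
As in Lemma~\ref{LEM:cpt}, a subsequence converges to a solution $U\in L^\infty_t\dot H^1_x$ of $i\dt U+\Delta U=|U|^2U$. The bound \eqref{unit} on $[-1,1]$ is scale-invariant. It gives $\nb U\in L^3_{t,x}$ and $U\in L^6_{t,x}$ on all of $\R\times\R^4$.

For each $t$, the functions $N_n^{-2}Z_n(t/N_n^2,\cdot/N_n)$ converge weakly to $|\nb|U(t)$. In particular, $U(0)\neq0$. Also $N_n^{-2}H(N_n\xi)\to|\xi|^2$. So rescaling \eqref{nw} and passing to the limit gives
\[
\|P_Ne^{-i\tau\Delta}|\nb|U(\tau)\|_{L^\infty}\lesssim|\tau|^{-1}.
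\]
Thus $e^{-i\tau\Delta}\nb U(\tau)\wto0$ as $\tau\to\infty$.

Divide $\R$ into finitely many intervals $I$ on which $\|U\|_{L^6_{t,x}}$ is small. If $e^{-it\Delta}\nb U(t)$ vanishes at the right endpoint of $I$, then Strichartz estimates give
\[
\|\nb U\|_{L^3(I\times\R^4)}\lesssim\|U\|_{L^6(I\times\R^4)}^2\|\nb U\|_{L^3(I\times\R^4)},
\]
and so $U=0$ on $I$. Proceeding from right to left, we find $U\equiv0$, a contradiction.
\end{proof}

By \eqref{fZ}, we have $\|f\|_{L^2}\lesssim\|Z\|_{L^2}+\|v\|_{L^4}\|f\|_{L^2}$. We decrease $\eta$ so that $\|v\|_{L^4}\leq\eta$ implies $\|f\|_{L^2}\lesssim\|Z\|_{L^2}$.

\begin{lemma}\label{LEM:gap}
If $w\neq0$ is non-radiative, then $\sup_{t\leq T}\|w(t)\|_{L^4}>\eta$ for every $T$.
\end{lemma}

\begin{proof}
Otherwise, Lemma~\ref{LEM:slab}, \eqref{L6}, and \eqref{N} give $\N\in L^{3/2}((-\infty,T]\times\R^4)$. Then $W(t)$ converges strongly as $t\to-\infty$, and its limit is $W_-=0$. Hence $\|w(t)\|_\E\to0$, and so $E(w)=0$.
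\end{proof}

By Lemma~\ref{LEM:lim}(b), we can fix $M$ such that $\|(1-\Pi_M)w(t)\|_{L^4}\leq\eta/2$ for all non-radiative $w$ and all $t$. For every solution,
\begin{equation}\label{mid}
\|\Pi_Mv\|_{L^4}^2\leq\|\Pi_Mv\|_{L^2}\|\Pi_Mv\|_{L^\infty}\lesssim M\|\Pi_Mv\|_{L^\infty}.
\end{equation}
So there is $\eta_0>0$ such that $\|\Pi_Mv\|_{L^\infty}\leq\eta_0$ implies $\|\Pi_Mv\|_{L^4}\leq\eta/2$. We say that $(t,x)$ is \emph{marked} for $v$ if
\[
|\Pi_Mv(t,x)|>\eta_0 .
\]
By Lemma~\ref{LEM:gap}, a non-zero non-radiative solution has marked points at arbitrarily negative times. By time reversal, it also has them at arbitrarily positive times.

\begin{lemma}\label{LEM:chain}
For every solution $v$, there are $T$ and $L$ with the following property. For each marked point $(t,x)$ with $t\geq T$, there is a marked point $(t',x')$ with $1\leq t-t'\leq L$ and $|x-x'|\leq L$. If $v$ is non-radiative, no restriction on $t$ is needed.
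\end{lemma}

\begin{proof}
If not, there are marked points $(t_n,x_n)$ for which the conclusion fails with $L=n$ and $(v,t_n)$ is settled. A subsequence of $v(t_n+\cdot,x_n+\cdot)$ converges to a non-radiative $w$ with $|\Pi_Mw(0,0)|\geq\eta_0$. Then $w$ has a marked point $(\tau,y)$ with $\tau\leq-1$. So $(t_n+\tau,x_n+y)$ is marked for $v$ when $n$ is large, a contradiction.
\end{proof}

Iterating the lemma, we join any marked point with $t\geq T$ by a chain of marked points to one with time in $[T-L,T)$. The marked points with times in $[T-L,T]$ form a bounded set, since $v\in C_t\E$. Therefore
\begin{equation}\label{lin}
|x|\leq C+Lt\qquad\text{for all marked points with }t\geq T .
\end{equation}

\subsection{The speed of marked points}

\begin{proposition}\label{PROP:sound}
If $(t_n,x_n)$ are marked points of a solution $v$, with $t_n\to\infty$ and $x_n/t_n\to y_0$, then $|y_0|\leq\sqrt2$.
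\end{proposition}

\begin{proof}
Suppose that $|y_0|>\sqrt2$.

\smallskip
\emph{Step 1: a stationary supersonic solution.}
Interpolate linearly along the chain ending at $(t_n,x_n)$, and extend by constants. This gives an $L$-Lipschitz curve $\gamma_n:\R\to\R^4$ with $\gamma_n(t_n)=x_n$ and $\gamma_n(T)=O(1)$. The curve passes through a marked point during every subinterval of $[T,t_n]$ of length $L$.

Let $\mathfrak X$ be the set of pairs $(w,\gamma)$, where $w$ is a solution and $\gamma$ is an $L$-Lipschitz curve with $\gamma(0)=0$. We use local uniform convergence for $\gamma$. By Lemma~\ref{LEM:cpt}, $\mathfrak X$ is a compact metrizable space. It carries the continuous flow
\[
\Theta_t(w,\gamma)=\big(w(t+\cdot,\gamma(t)+\cdot),\ \gamma(t+\cdot)-\gamma(t)\big).
\]
Let $\nu_n$ be the law of $\Theta_t(v,\gamma_n)$, given by the same formula, with $t$ uniformly distributed in $[T,t_n]$. A subsequence of $\nu_n$ converges to an invariant probability measure $\nu$, and $\int\gamma(1)\,d\nu=y_0$.

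The closed set $\{\max_{0\leq t\leq L}|\Pi_Mw(t,\gamma(t))|\geq\eta_0\}$ has $\nu_n$-measure tending to $1$. Hence $w\neq0$ holds $\nu$-almost surely. We pass to an ergodic component, with expectation $\EE$, for which $w\neq0$ almost surely and $y:=\EE\,\gamma(1)$ satisfies $|y|>\sqrt2$.

From now on, $u=1+w$ and $q=|u|^2-1$. Let
\[
S=4\Re(\nb\bar u\otimes\nb u)+q^2\,\mathrm{Id}.
\]
This matrix is non-negative, and $8E(w)\leq\int\operatorname{tr}S\,dx\leq16E(w)$. Thus $\bar S:=\EE\int S(0,x)\,dx$ is non-negative and non-zero. By Birkhoff's theorem, almost surely, as $t\to\infty$,
\begin{equation}\label{Birk}
\frac{\gamma(t)}t\to y\qquad\text{and}\qquad\frac1t\int_0^t\!\int S\,dx\,dt'\to\bar S .
\end{equation}

\smallskip
\emph{Step 2: an upper bound for the emitted sound.}
With $j=\Im(\bar u\nb u)$, the local conservation laws of mass and momentum read
\[
\dt q=-2\dv j,\qquad
\dt j=-2\dv\Re(\nb\bar u\otimes\nb u)+\tfrac12\nb\Delta q-\nb(q+\tfrac12q^2).
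\]
They follow by mollification, since $\nb(qu)\in L^1_{t,\loc}L^2_x$. Combining them, we get
\begin{equation}\label{wave}
\dt^2q+H^2q=\partial_k\partial_lS_{kl}.
\end{equation}

Fix a real $m\in C_c^\infty(\R^4\setminus\{0\})$ that equals $1$ on the unit sphere. Write $\hat S(t,\xi)=\int e^{-ix\cdot\xi}S\,dx$. For $\ld\geq1$, put $h_\ld(\xi)=\ld H(\xi/\ld)$ and
\[
g_\ld(t,\xi)=m(\xi)\,e^{ith_\ld(\xi)}\,\xi\cdot\hat S(\ld t,\xi/\ld)\xi,\qquad
\mathcal I_\ld(\tau)=\EE\Big\|\int_0^\tau g_\ld(t)\,dt\Big\|_{L^2_\xi}^2 .
\]
By \eqref{wave},
\[
\dt\big[e^{itH(\xi)}(H(\xi)\hat q+i\dt\hat q)\big]=-ie^{itH(\xi)}\,\xi\cdot\hat S\xi .
\]
The energy bounds $q$ in $L^2$ and $j$ in $L^2+L^{4/3}$. Hence the bracket is bounded in $L^2_\xi$ on compact sets, uniformly in time. It follows that $\sup_\tau\mathcal I_\ld(\tau)<\infty$ for each $\ld$.

By invariance, $R_\ld(t-t'):=\EE\langle g_\ld(t),g_\ld(t')\rangle$ depends only on $t-t'$; the spatial translation in $\Theta$ multiplies both factors by the same phase. On the support of $m$, the phases $h_\ld$ are uniformly smooth. Their Hessians have three eigenvalues bounded away from zero, namely those in the angular directions. So, as for the wave equation,
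\[
\sup_z\Big|\int m(\xi)^2\xi^\alpha e^{i(th_\ld(\xi)-z\cdot\xi)}\,d\xi\Big|\lesssim(1+|t|)^{-3/2}\qquad\text{for }|\alpha|=4,
\]
uniformly in $\ld$. Since $S$ is bounded in $L^\infty_tL^1_x$, we get $|R_\ld(t)|\lesssim(1+|t|)^{-3/2}$ uniformly in $\ld$. Now
\[
\mathcal I_\ld(\tau)=\tau\int_\R R_\ld(t)\,dt-\int_\R\min(|t|,\tau)R_\ld(t)\,dt .
\]
The last term is $O(\tau^{1/2})$. Boundedness in $\tau$ therefore forces $\int R_\ld=0$. We conclude that
\begin{equation}\label{upper}
\mathcal I_\ld(\tau)\leq C\tau^{1/2},\qquad\text{with $C$ independent of $\ld$ and $\tau$.}
\end{equation}

\smallskip
\emph{Step 3: a lower bound.}
Fix $\tau$ and $\xi$, and let $\ld\to\infty$. By invariance and dominated convergence,
\[
\EE\Big|\hat S(\ld t,\xi/\ld)-e^{-i\xi\cdot\gamma(\ld t)/\ld}\int S(\ld t,x)\,dx\Big|
\leq\EE\int|e^{-ix\cdot\xi/\ld}-1|\,|S(0,x)|\,dx\to0,
\]
uniformly in $t$. By \eqref{Birk}, almost surely $\gamma(\ld t)/\ld\to yt$ uniformly on $[0,\tau]$, and $\int S(\ld t,x)\,dx\wto\bar S$ weakly in $L^2([0,\tau])$. Also $h_\ld(\xi)\to\sqrt2|\xi|$. All these quantities are uniformly bounded, so
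\[
\lim_{\ld\to\infty}\mathcal I_\ld(\tau)=\int m(\xi)^2(\xi\cdot\bar S\xi)^2\Big|\int_0^\tau e^{it\phi(\xi)}\,dt\Big|^2d\xi,
\qquad\phi(\xi)=\sqrt2|\xi|-y\cdot\xi .
\]
Since $|y|>\sqrt2$, the Mach cone $\{\phi=0\}$ spans $\R^4$. On the other hand, $\xi\cdot\bar S\xi$ vanishes only on the proper subspace $\ker\bar S$. So there is a unit vector $\xi_0$ with $\phi(\xi_0)=0$ and $\xi_0\cdot\bar S\xi_0>0$.

For large $\tau$, the set $\{|\phi|\leq1/\tau\}$ has measure $\gtrsim1/\tau$ in a small fixed neighborhood of $\xi_0$. On this set the integrand is $\gtrsim\tau^2$. Thus the limit is $\gtrsim\tau$, which contradicts \eqref{upper}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{THM:1}]
Suppose that $t_n\to\infty$ and that $v(t_n,x_n+\cdot)$ does not converge weakly to zero. By Lemmas~\ref{LEM:cpt} and~\ref{LEM:lim}, a subsequence of the translates converges to a non-zero non-radiative solution. That solution has a marked point. Hence, along the subsequence, $v$ has marked points at bounded distance from $(t_n,x_n)$.

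Conversely, translates to marked points do not converge weakly to zero. So $\V$ is exactly the set of limits of $x/t$ along marked points with $t\to\infty$. It is closed, and by Proposition~\ref{PROP:sound} it lies in $\{|y|\leq\sqrt2\}$.

We next claim that
\begin{equation}\label{L4}
\|v(t)\|_{L^4(t\Gamma)}\to0\qquad\text{for every closed set $\Gamma$ disjoint from }\V .
\end{equation}
If this fails along $t_n\to\infty$, then Lemma~\ref{LEM:lim}(b) gives a fixed $M'$ such that $\|\Pi_{M'}v(t_n)\|_{L^4(t_n\Gamma)}\gtrsim1$ for large $n$. As in \eqref{mid}, there are $x_n\in t_n\Gamma$ with $|\Pi_{M'}v(t_n,x_n)|\gtrsim1$. By the first paragraph and \eqref{lin}, a subsequence of $x_n/t_n$ converges. Its limit lies in $\Gamma\cap\V$, a contradiction.

Let $\mathcal K$ be the convex hull of $\V$; it is compact and possibly empty. Consider the closed half-spaces $\{y\cdot e\geq\sigma\}$ with $|e|=1$ and $|\sigma|\leq2$ that are disjoint from $\mathcal K$. A slightly larger half-space is still disjoint from $\mathcal K$. So \eqref{L4}, Proposition~\ref{PROP:half}, and rotation invariance prove \eqref{main2} for each of them.

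The interiors of these half-spaces cover $\R^4\setminus\mathcal K$, and the eight half-spaces $\{\pm y_j\geq2\}$ cover the complement of a cube. Hence finitely many of them cover any closed $\Gamma$ disjoint from $\mathcal K$. This proves \eqref{main2}, and with it \eqref{main}. Uniqueness of $v_+$ follows by applying \eqref{all} to the difference of two candidates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:2}]
(i) For a travelling wave of velocity $c$, we have
\[
\langle W(t),\varphi\rangle=\langle Z(0,\cdot-ct),e^{-itH}\varphi\rangle\to0\qquad\text{as }t\to\pm\infty,
\]
by \eqref{disp} and density. So travelling waves are non-radiative, and $E_*<\infty$ by \cite[Corollary 1.2]{Maris}. Take $E_0>E_*$. Lemma~\ref{LEM:gap} and Sobolev's inequality give $E_*>0$.

Translate each term of a minimizing sequence so that the origin is marked. By Lemmas~\ref{LEM:cpt} and~\ref{LEM:lim}, a subsequence converges to a non-zero non-radiative solution $w$. Necessarily $E(w)=E_*$.

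By Lemma~\ref{LEM:chain}, $w$ has a marked point in every time interval of length $L$. So for any times $t_n$, there are $x_n$ such that a subsequence of $w(t_n+\cdot,x_n+\cdot)$ has a non-zero non-radiative limit. This limit has energy at least $E_*$. Thus no energy is lost, and the weak convergence of $\nb w$ and $q$ in $L^2$ at the times $t_n$ is strong. Since $2\Re w=q-|w|^2$, the convergence holds in $\E$.

(ii) We pass to subsequences freely. Suppose that $w^1,\dots,w^J$ have been found as limits of $v(t_n+\cdot,x_n^j+\cdot)$, with $|x_n^j-x_n^k|\to\infty$ for $j\neq k$. Put
\[
r_n=v(t_n)-\sum_{j\leq J}w^j(0,\cdot-x_n^j).
\]
If $r_n$ does not tend to zero in $L^4$, then Lemma~\ref{LEM:lim}(b) and \eqref{mid} give points $x_n$ such that $r_n(x_n+\cdot)$ has a non-zero weak limit. Since $r_n(x_n^j+\cdot)\wto0$, we have $|x_n-x_n^j|\to\infty$. So $v(t_n+\cdot,x_n+\cdot)$ has a non-zero non-radiative limit $w^{J+1}$. As in the proof of Theorem~\ref{THM:1}, we may assume that $x_n/t_n$ converges to a point of $\V$.

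Fix $R>0$ and $\sigma>\sqrt2$. For large $n$, the balls $\{|x-x_n^j|<R\}$ and the region $\{|x|\geq\sigma t_n\}$ are pairwise disjoint. By \eqref{main} and \eqref{L4}, the energy of $v(t_n)$ in the latter region is
\[
\tfrac12\|v_+(t_n)\|_{\E(\{|x|\geq\sigma t_n\})}^2+o(1).
\]
Use weak lower semicontinuity on the balls, and let $R\to\infty$ and $\sigma\downarrow\sqrt2$. By \eqref{all}, we obtain the stated energy inequality. In particular $J\leq E(v)/E_*$, so the procedure terminates.

(iii) If $\V=\emptyset$, then \eqref{main2} with $\Gamma=\R^4$ shows that $v$ scatters. A scattering solution tends to zero in $L^4$.

If $\V\neq\emptyset$, then by Lemma~\ref{LEM:chain} there is a marked point in every time interval of length $L$ beyond $T$. Suppose that $\|v(t_n)\|_{L^4}\to0$ with $t_n\to\infty$. Then suitable translates $v(t_n+\cdot,x_n+\cdot)$ have a limit $w\neq0$ with $w(0)=0$. This contradicts conservation of energy. Hence $\liminf_{t\to\infty}\|v(t)\|_{L^4}>0$, which proves the first assertion.

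If $E(v)<E_*$, then $v$ has no non-zero non-radiative limit, so $\V=\emptyset$. Finally, the minimizer in (i) has $v_+=0$ and positive energy, so it does not scatter.
\end{proof}

\end{document}
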